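\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}
\let\Re\relax
\DeclareMathOperator{\Re}{Re}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\kf}{\mathfrak{k}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\af}{\mathfrak{a}}
\newcommand{\tf}{\mathfrak{t}}
\newcommand{\nf}{\mathfrak{n}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cP}{\mathcal{P}}
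\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\HC}{{\mathrm{HC}}}
\newcommand{\RP}{\R{\rm P}}
\newcommand{\git}{/\!\!/}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{theoremalph}{Theorem}
\renewcommand{\thetheoremalph}{\Alph{theoremalph}}
\numberwithin{equation}{section}

\title{A finiteness criterion for symmetry breaking operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G'\subseteq G$ be real reductive linear groups and $\pi$ a Casselman--Wallach representation of $G$. We prove that the space of symmetry breaking operators from $\pi$ to $\tau$ is finite-dimensional for every irreducible representation $\tau$ of $G'$ if and only if the Poisson bracket of any two $G'$-invariant polynomials vanishes on the associated variety of $\pi$. The same criterion holds for Harish-Chandra modules. This extends the finiteness theorem of Kobayashi and Oshima from pairs of groups to individual representations, with no assumption on the pair or on the spectrum of the restriction.\\
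For sections of vector bundles over a flag manifold $G/P$ the criterion says that a minimal parabolic subgroup of $G'$ has an open orbit on $G/P$. For general linear groups every irreducible representation reduces to this case.
\end{abstract}
\maketitle

\section*{Introduction}

The group $\GL(n+1,\R)$ acts on the smooth sections of any equivariant line bundle over $\RP^n$. Frahm and Weiske~\cite{FW} found all $\GL(n,\R)$-intertwining operators from such a space to the sections of a line bundle over $\RP^{n-1}$. For each choice of bundles these operators form a space of dimension at most two, with an explicit basis.

A classification of this kind presupposes that the spaces of intertwining operators are finite-dimensional. For $(\GL(n+1,\R),\GL(n,\R))$ this is true for all representations, but few pairs of groups have this property. For the other pairs the answer depends on the representation. In this paper we determine, for an arbitrary reductive pair, exactly which representations lead to finite-dimensional spaces.

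\subsection*{Symmetry breaking operators}
Let $G'_\C\subseteq G_\C$ be connected reductive algebraic groups defined over $\R$, and let $G'\subseteq G$ be open subgroups of their groups of real points. By a \emph{representation} $\pi$ of $G$ or $\tau$ of $G'$ we mean a Casselman--Wallach representation, i.e.\ a smooth admissible Fr\'echet representation of moderate growth and finite length. The elements of $\Hom_{G'}(\pi|_{G'},\tau)$, the continuous intertwining operators, are called \emph{symmetry breaking operators}. We say that $\pi|_{G'}$ has \emph{finite multiplicities} if
\begin{equation}\tag{F}
\dim\Hom_{G'}(\pi|_{G'},\tau)<\infty\qquad\text{for all irreducible representations $\tau$ of $G'$.}
\end{equation}
We study three questions.
\begin{enumerate}
\item[\textbf{Q1}:] Which representations $\pi$ satisfy (F)?
\item[\textbf{Q2}:] Is the answer the same for Harish-Chandra modules?
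\item[\textbf{Q3}:] Over which flag manifolds do sections of vector bundles satisfy (F)?
\end{enumerate}

Choose compatible Cartan decompositions $\g=\kf\oplus\s$ and $\g'=\kf'\oplus\s'$, with maximal compact subgroups $K'\subseteq K$. Let $K'_\C\subseteq K_\C$ be the connected subgroups of $G_\C$ with Lie algebras $\kf'_\C\subseteq\kf_\C$. We identify $\g_\C$ with its dual and write $\pr:\g_\C\to\g'_\C$ for the orthogonal projection. Polynomials on $\g_\C$ carry the Lie--Poisson bracket. The associated variety $\cV(\pi)\subseteq\s_\C$ is a closed union of finitely many nilpotent $K_\C$-orbits. Our main result answers \textbf{Q1}.

\begin{theoremalph}[Finiteness criterion]\label{thm:A}
For every representation $\pi$ of $G$, property {\rm(F)} is equivalent to each of the following conditions.
\begin{enumerate}
\item[\rm(N)] If $x\in\cV(\pi)$ and $\pr(x)$ is nilpotent, then $0\in\overline{K'_\C\cdot x}$.
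\item[\rm(D)] $\dim X\git K'_\C=\dim\overline{\pr(X)}\git K'_\C$ for every irreducible component $X$ of $\cV(\pi)$.
\item[\rm(P)] $\{p,q\}$ vanishes on $\cV(\pi)$ for all $G'$-invariant polynomials $p,q$ on $\g_\C$.
\end{enumerate}
In particular, {\rm(F)} passes from $\pi$ to every representation $\pi_1$ with $\cV(\pi_1)\subseteq\cV(\pi)$, for instance to all subquotients of $\pi$.
\end{theoremalph}

As an illustration let $G'=\SL(2,\R)$ be the diagonal in $G=\SL(2,\R)^n$, $n\geq3$, and let $\pi$ be a tensor product of infinite-dimensional irreducible representations. Each component of $\cV(\pi)$ has the form $\C^a\times\C^b$, $a+b=n$, and $K'_\C\cong\C^\times$ acts on the two factors with opposite weights. The two dimensions in (D) are $n-1$ and $1$ if $ab\neq0$, and both are $0$ otherwise. So (F) holds exactly when all factors are highest weight modules or all are lowest weight modules. Thus (F) cannot be read off from the annihilator of $\pi$.

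\subsection*{Algebraic symmetry breaking operators}
Let $\pi_\HC$ be the underlying $(\g,K)$-module of $\pi$, and let $\cZ'$ be the center of the complexified enveloping algebra $U(\g')$. The next theorem answers \textbf{Q2}.

\begin{theoremalph}[Harish-Chandra modules]\label{thm:B}
Property {\rm(F)} is also equivalent to each of the following conditions.
\begin{enumerate}
\item[\rm(A)] $\dim\Hom_{(\g',K')}(\pi_\HC,\tau_\HC)<\infty$ for all irreducible representations $\tau$ of $G'$.
\item[\rm(Z)] Every $K'$-isotypic component of $\pi_\HC$ is a finitely generated $\cZ'$-module.
\end{enumerate}
In this case the dimensions in {\rm(A)} are bounded on the set of all $\tau$ containing a given $K'$-type, and all spaces $\Ext^i_{(\g',K')}(\pi_\HC,\tau_\HC)$ are finite-dimensional.
\end{theoremalph}

\subsection*{Flag manifolds and general linear groups}
Let $P=MAN\subseteq G$ be a parabolic subgroup, $\xi\neq0$ a finite-dimensional representation of $M$ and $\lambda\in\af_\C^*$. The representation $\pi_{\xi,\lambda}=\Ind_P^G(\xi\otimes e^\lambda\otimes1)$ acts on the sections of a vector bundle over $G/P$. Let $P'\subseteq G'$ be a minimal parabolic subgroup. The answer to \textbf{Q3} is as follows.

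\begin{theoremalph}[Generalized principal series]\label{thm:C}
The restriction $\pi_{\xi,\lambda}|_{G'}$ has finite multiplicities if and only if $P'$ has an open orbit on $G/P$.
\end{theoremalph}

If $\pi$ is an irreducible representation of $\GL(n,\mathbb F)$, $\mathbb F=\R,\C,\mathbb H$, its wave front set is the closure of a single nilpotent orbit. Let $(n_1,\ldots,n_l)$ be the transpose of the Jordan type of this orbit and $P_\pi$ the parabolic subgroup with these block sizes. For a product of such groups we define $P_\pi$ factor by factor.

\begin{theoremalph}[General linear groups]\label{thm:D}
Let $G$ be a product of groups $\GL(n,\mathbb F)$, let $G'$ be any reductive subgroup as above, and let $\pi$ be irreducible. Then $\pi|_{G'}$ has finite multiplicities if and only if $P'$ has an open orbit on $G/P_\pi$.
\end{theoremalph}

For $G'=\GL(a,\R)\times\GL(b,\R)\subseteq\GL(a+b,\R)$, $1\leq a\leq b$, the list in \cite{MWZ} makes this explicit. Property (F) holds if and only if $a=1$, or $l\leq2$, or $l=3$ and $a=2$, or $l=3$ and some $n_i=1$.

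\subsection*{Representation theoretic context}
Deciding finiteness of multiplicities belongs to the first stage of Kobayashi's program for branching problems~\cite{Ko15}. Kobayashi and Oshima~\cite{KO} proved that \emph{all} representations of $G$ satisfy (F) if and only if $P'$ has an open orbit on $G/P$ for a minimal parabolic subgroup $P$. This is recovered from Theorems~\ref{thm:A} and~\ref{thm:C} and the subrepresentation theorem.

For an individual representation, criteria were known for two stronger properties. The first is admissibility, i.e.\ discrete decomposability with finite multiplicities; see Kobayashi~\cite{Ko21} and Kitagawa~\cite{Ki26}. For compact $G'$ this is the same as (F), and (N) is the known criterion~\cite{Ko21}. The second is uniform boundedness of the multiplicities. Kitagawa~\cite{Ki21} characterized it by polynomial identities for $U(\g)^{G'}$ and by coisotropy of the complex nilpotent orbit attached to the annihilator of $\pi$. His work is the closest to ours: condition (P) asks on $\cV(\pi)$ for what coisotropy gives on $G_\C\cdot\cV(\pi)$.

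Sufficient conditions for finiteness were given by Yamashita~\cite{Ya} and Aizenbud--Gourevitch~\cite{AG}. In Theorem~\ref{thm:C}, finiteness was known when $G_\C/P_\C$ is a spherical $G'_\C$-variety \cite{AG,Ki21,Ko22}. It does not follow from counting orbits, since Tauchi~\cite{Ta} found a non-reductive group with finitely many orbits on a real projective space and infinite multiplicities. To our knowledge no necessary and sufficient condition for (F) was available in general. We do not treat non-linear groups, nor multiplicities in direct integrals.

The main difficulty is the necessity of the criterion, which requires a large supply of \emph{continuous} operators. We propagate a $K$-finite vector by the multitemporal wave equation of $G'$ \cite{STS} (compare the multipliers of \cite{Ar}) and show that the solution is holonomic. We then decompose it into eigenvectors by Mellin transforms, regularized by Bernstein's method~\cite{Be}. The idea of passing from polynomial identities to Poisson brackets is taken from \cite{Ki21}. The equivalence of (N) and (D) is an analogue of Losev's equidimensionality theorem for invariant moment maps~\cite{Lo}. The sufficiency of (N) is a filtration argument of the type used in \cite{Ko21,Ya}.

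\subsection*{Structure of this article}
Section~\ref{sec:setting} fixes notation and constructs elements of $U(\g)^{G'}$ which annihilate finite-dimensional modules. In Section~\ref{sec:geometry} we show that (N), (D) and (P) are equivalent. Section~\ref{sec:algebraic} proves (N)$\Rightarrow$(Z)$\Rightarrow$(A)$\Rightarrow$(F), and Section~\ref{sec:smooth} proves (F)$\Rightarrow$(P). Theorems~\ref{thm:C} and~\ref{thm:D} are deduced in Section~\ref{sec:flag}. Two appendices state the facts we use about holonomic functions and the spherical transform.

\section{Symmetry breaking operators and associated varieties}\label{sec:setting}

\subsection{Groups and invariants}
By a theorem of Mostow we may assume that $G'\subseteq G\subseteq\GL(m,\R)$ are stable under transposition, and that $\kf$ and $\s$ consist of skew-symmetric and symmetric matrices. We use the form $\langle x,y\rangle=\tr(xy)$ to identify $\gr U(\g)=S(\g_\C)$ with $\C[\g_\C]$. Then
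\[ \{p,q\}(x)=\langle x,[\nabla p(x),\nabla q(x)]\rangle=\langle\nabla p(x),[\nabla q(x),x]\rangle. \]
Put
\[ \cB=U(\g)^{G'},\qquad\cP=\gr\cB=\C[\g_\C]^{G'},\qquad\cJ=\gr\cZ'=S(\g'_\C)^{G'}. \]
The common zeros of the homogeneous elements of $\cJ$ of positive degree are the $x\in\g_\C$ for which $\pr(x)$ is a nilpotent matrix.

If (F) holds, then by left exactness $\Hom_{G'}(\pi,\tau)$ is finite-dimensional for reducible $\tau$ as well. For the identity component $G'_0$ we have $\Hom_{G'}(\pi,\tau)\subseteq\Hom_{G'_0}(\pi,\tau)$ and $\Hom_{G'_0}(\pi,\tau_0)=\Hom_{G'}(\pi,\Ind_{G'_0}^{G'}\tau_0)$. Hence (F) does not change when $G$ and $G'$ are replaced by their identity components. Neither do $\cB$, $\cP$ and $\cV(\pi)$.

\subsection{Representations}\label{sec:CW}
Let $\cS(G)$ be the Fr\'echet space of smooth functions $\phi$ on $G$ such that $D\phi$ is bounded for every algebraic differential operator $D$. We use the Casselman--Wallach theorem in the following form \cite{BK}, \cite[Chapter~11]{Wa}. The functor $\pi\mapsto\pi_\HC$ is an equivalence onto the category of Harish-Chandra modules. Every $\pi$ is the space of smooth vectors of a representation on a Hilbert space $\cH$. If $v_1,\ldots,v_l$ generate $V=\pi_\HC$ over $U(\g)$, then
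\begin{equation}\label{eq:CW}
\cS(G)^l\to\pi,\qquad(\phi_i)\mapsto\sum_i\pi(\phi_i)v_i
\end{equation}
is surjective. We write $\pi^*\supseteq\cH^*$ for the continuous duals. Their $K$-finite vectors form the dual Harish-Chandra module $\widetilde V$. The elements of $V$ and $\widetilde V$ are analytic vectors in $\cH$ and $\cH^*$.

For a $K$-stable good filtration, $\gr V$ is a finitely generated $\C[\s_\C]$-module. Its support is the associated variety $\cV(V)=\cV(\pi)$, see \cite{Vo}. It is the union of the zero sets of the ideals $\gr\operatorname{Ann}_{U(\g)}(v_i)$. This gives:

\begin{lemma}\label{lem:symbol}
Let $c\neq0$ be a homogeneous polynomial. If each $v_i$ is annihilated by an element of $U(\g)$ whose principal symbol is a non-zero multiple of a power of $c$, then $c$ vanishes on $\cV(V)$.\qed
\end{lemma}

\subsection{Wronskians}

\begin{lemma}\label{lem:wronskian}
Let $p,q\in\cP$ be homogeneous with $c=\{p,q\}\neq0$. There is a countable multiplicatively closed set $\Sigma\subseteq\cB$ with the following properties.
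\begin{enumerate}
\item[\rm(i)] The principal symbol of each $d\in\Sigma$ is a non-zero multiple of a power of $c$.
\item[\rm(ii)] Every finite-dimensional $\cB$-module is annihilated by some $d\in\Sigma$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $a,b\in\cB$ with principal symbols $p,q$. For $n\geq1$ put
\[ d_n=\sum_{\epsilon}\sgn(\epsilon)\;b^{\epsilon(0)}\cdot(\ad a)(b^{\epsilon(1)})\cdots(\ad a)^n(b^{\epsilon(n)}), \]
where $\epsilon$ runs over the permutations of $\{0,\ldots,n\}$. This is the value at $(1,b,\ldots,b^n)$ of an alternating multilinear map. On a module of dimension at most $n$ the operators $1,b,\ldots,b^n$ are linearly dependent by the Cayley--Hamilton theorem, so $d_n$ acts by zero.

Every summand has order at most $(\deg p+\deg q-1)n(n+1)/2$. The symbol of $d_n$ in this order is $\det(D^k(q^j))_{0\leq j,k\leq n}$, where $D=\{p,\cdot\}$. By the chain rule there are $u_{ki}\in\cP$ with $u_{kk}=c^k$ such that $D^k(f(q))=\sum_{i\leq k}u_{ki}f^{(i)}(q)$ for all polynomials $f$ in one variable. So the matrix is a product of two triangular matrices, and its determinant is $\prod_{k=0}^nk!\,c^k$. Let $\Sigma$ be the set of finite products of the $d_n$.
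\end{proof}

\section{Invariant theory on the nilpotent cone}\label{sec:geometry}

In this section $\cV\subseteq\s_\C$ is any closed union of nilpotent $K_\C$-orbits, and (N), (D), (P) refer to $\cV$.

\subsection{Null cones}

\begin{lemma}\label{lem:euler}
Let $x\in\g_\C$ be such that $x$ and $\pr(x)$ are nilpotent and $\{p,q\}(x)=0$ for all $p,q\in\cP$. Then $0\in\overline{G'_\C\cdot x}$.
\end{lemma}

\begin{proof}
The assumptions define a closed $G'_\C$-stable set. We may therefore replace $x$ by a point of the closed orbit in $\overline{G'_\C\cdot x}$, and have to show $x=0$. Since $O=G'_\C\cdot x$ is now closed, the stabilizer $S$ of $x$ is reductive by Matsushima's theorem.

By the Jacobson--Morozov theorem there are $y\in\g_\C$ and $y'\in\g'_\C$ with $[y,x]=x$ and $[y',\pr(x)]=\pr(x)$. Projecting to $S$-invariants, we may assume that $S$ fixes $y$ and $y'$. The element $y_0=y-y'$ satisfies $\pr[y_0,x]=0$, which means that $y_0$ is orthogonal to $T_xO=[\g'_\C,x]$. Hence $h\cdot x\mapsto h\cdot y_0$ is an invariant regular section of the conormal bundle of $O$, i.e.\ an invariant element of $I/I^2$, where $I$ is the ideal of $O$. By complete reducibility it lifts to an invariant $q\in I$. Thus $q\in\cP$ and $\nabla q(x)=y_0$.

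For homogeneous $p\in\cP$, invariance and Euler's identity give
\[ 0=\{p,q\}(x)=\langle\nabla p(x),x-[y',x]\rangle=\deg(p)\,p(x). \]
Since invariants separate closed orbits, $x=0$.
\end{proof}

\begin{lemma}\label{lem:KN}
If $x\in\s_\C$ and $0\in\overline{G'_\C\cdot x}$, then $0\in\overline{K'_\C\cdot x}$.
\end{lemma}

\begin{proof}
Let $y\in\overline{K'_\C\cdot x}$ minimize $\|y\|^2=\tr(y\bar y^\top)$. As $y$ is symmetric, the derivative of $\|\Ad(e^{tZ})y\|^2$ at $t=0$ is $2\Re\langle Z,[y,\bar y]\rangle$. It vanishes for $Z\in\kf'_\C$ by minimality, and for $Z\in\s'_\C$ because $[y,\bar y]\in\kf_\C$. By the Kempf--Ness theorem~\cite{KN}, a critical point of the norm on a $G'_\C$-orbit is a minimum. But $y$ lies in the null cone of $G'_\C$, so $y=0$.
\end{proof}

\begin{lemma}\label{lem:hilbert}
Assume {\rm(N)}. Let $R$ be the quotient of $\C[\s_\C]$ by a homogeneous $K'_\C$-stable ideal whose zero set lies in $\cV$. Then $R^{K'_\C}$ is a finitely generated $\cJ$-module.
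\end{lemma}

\begin{proof}
Let $\cJ_+\subseteq\cJ$ be the ideal of elements without constant term. By (N), a homogeneous $r\in R^{K'_\C}$ of positive degree vanishes on the zero set of $\cJ_+R$. So a power of $r$ lies in $\cJ_+R\cap R^{K'_\C}=\cJ_+R^{K'_\C}$. Since $R^{K'_\C}$ is a finitely generated algebra, $R^{K'_\C}/\cJ_+R^{K'_\C}$ is finite-dimensional. Now apply the graded Nakayama lemma.
\end{proof}

\subsection{Equivalence of the geometric conditions}

\begin{prop}\label{prop:geometry}
The conditions {\rm(N)}, {\rm(D)} and {\rm(P)} are equivalent.
\end{prop}

\begin{proof}
Lemmas~\ref{lem:euler} and~\ref{lem:KN} give (P)$\Rightarrow$(N).

Let $X$ be an irreducible component of $\cV$. It is a $K_\C$-stable cone. Put $X'=\overline{\pr(X)}$, so that $\C[X']\subseteq\C[X]$. The image of $\cJ$ in $\C[X]$ lies in $\C[X']^{K'_\C}$. Hence Lemma~\ref{lem:hilbert} for $R=\C[X]$ gives (N)$\Rightarrow$(D).

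Assume (D). For $q\in\cP$ and $x\in\s_\C$ write $\nabla q(x)=q_\kf(x)+q_\s(x)\in\kf_\C\oplus\s_\C$. Invariance of $q$ means $\pr[\nabla q(x),x]=0$, and the $\s_\C$-component of this equation is $\pr[q_\kf(x),x]=0$. The polynomial vector field $\vartheta_q(x)=[q_\kf(x),x]$ is tangent to the $K_\C$-orbits. It therefore defines a derivation of the domain $\C[X]$, and this derivation vanishes on $\C[X']$. By (D), each $p|_X$ with $p\in\cP$ is algebraic over $\C[X']$, so $\vartheta_qp=0$ on $X$. For $x\in X$ we obtain
\[ \{p,q\}(x)=\langle x,[p_\s(x),q_\kf(x)]+[p_\kf(x),q_\s(x)]\rangle=\vartheta_qp(x)-\vartheta_pq(x)=0.\qedhere \]
\end{proof}

\section{Symmetry breaking operators between Harish-Chandra modules}\label{sec:algebraic}

Let $V$ be a Harish-Chandra module for $(\g,K)$. We write $V(\delta)$ for its isotypic component of type $\delta\in\widehat{K'}$.

\begin{prop}\label{prop:fg}
If $\cV(V)$ satisfies {\rm(N)}, then every $V(\delta)$ is finitely generated over $\cZ'$.
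\end{prop}

\begin{proof}
Let $R=\C[\s_\C]/\operatorname{Ann}(\gr V)$. By Hilbert's finiteness theorem the $K'_\C$-isotypic components of $\gr V$ are finitely generated over $R^{K'_\C}$. By Lemma~\ref{lem:hilbert} they are finitely generated over $\cJ=\gr\cZ'$. The $\cJ$-module $\gr(V(\delta))$ is contained in a finite sum of such components, so it is finitely generated. Lifts of homogeneous generators generate $V(\delta)$.
\end{proof}

\begin{prop}\label{prop:ext}
Assume that each $V(\delta)$ is generated over $\cZ'$ by $n_\delta<\infty$ elements. Let $V'$ be an irreducible $(\g',K')$-module with $V'(\delta)\neq0$. Then
\[ \dim\Hom_{(\g',K')}(V,V')\leq n_\delta(\dim\delta)^2, \]
and $\Ext^i_{(\g',K')}(V,V')$ is finite-dimensional for all $i$.
\end{prop}

\begin{proof}
A non-zero homomorphism $V\to V'$ is surjective, hence non-zero on $V(\delta)$. So a homomorphism is determined by the images in $V'(\delta)$ of the $n_\delta$ generators. By the subrepresentation theorem, $\dim V'(\delta)\leq(\dim\delta)^2$.

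The space $\Ext^i_{(\g',K')}(V,V')$ is dual to $H_i(\g',K';V\otimes\widetilde{V'})$. Resolve $\widetilde{V'}$ by projective modules $Q_j=U(\g')\otimes_{U(\kf')}E_j$ with finite-dimensional $K'$-modules $E_j$. The homology is computed by the coinvariants of $V\otimes Q_j$. These are the finitely generated $\cZ'$-modules $(V\otimes E_j)^{K'}$. On coinvariants the action of $z\in\cZ'$ on $V$ agrees with that of its transpose on $Q_j$, which is homotopic to a scalar. Thus the homology is a finitely generated $\cZ'$-module on which $\cZ'$ acts by a character.
\end{proof}

This proves (N)$\Rightarrow$(Z)$\Rightarrow$(A). Since $\pi_\HC$ is dense in $\pi$, we also have (A)$\Rightarrow$(F).

\section{Smooth symmetry breaking}\label{sec:smooth}

We now prove (F)$\Rightarrow$(P). We assume that $G$ and $G'$ are connected and that $\pi$ satisfies (F), and we use the notation of Section~\ref{sec:CW}. Let $\Sigma$ be as in Lemma~\ref{lem:wronskian}, and let $E$ be a finite-dimensional algebraic representation of $G'_\C$. On $\pi^*\otimes E$ the group $G'$ and the algebra $\cZ'$ act diagonally. The algebra $\cB$ acts on the first factor, and these actions commute.

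Let $\af'\subseteq\s'$ be maximal abelian, let $\mathfrak b'$ be maximal abelian in the centralizer $\mathfrak m'$ of $\af'$ in $\kf'$, and put $\tf=\af'\oplus i\mathfrak b'$. This is a Euclidean space, and $\tf_\C$ is the Lie algebra of a maximal torus $T_\C\subseteq G'_\C$. The Weyl group $W$ of $T_\C$ acts orthogonally on $\tf$. Let $\gamma:\cZ'\to S(\tf_\C)^W$ be the Harish-Chandra isomorphism. We regard elements of $S(\tf_\C)$ both as polynomials on $\tf_\C^*$ and as differential operators on $\tf$.

We identify $\tf$ with $T=\exp\tf$. A basis $x_1,\ldots,x_r$ of the character group of $T_\C$ gives $T\cong\R_{>0}^r$. Put $\partial_j=x_j\,\partial/\partial x_j$.

\subsection{Eigenfunctionals}

\begin{lemma}\label{lem:eigen}
For every $\mu\in\tf_\C^*$ the $\cB$-module
\[ \cE_\mu=\{\eta\in(\pi^*\otimes E)^{K'}:z\eta=\gamma(z)(\mu)\eta\text{ for all }z\in\cZ'\} \]
is finite-dimensional.
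\end{lemma}

\begin{proof}
Let $\|h\|$ be the larger of the operator norms of $h$ and $h^{-1}$. Let $\tau_n$ be the space of $f\in C^\infty(G'/K')$ on which $\cZ'$ acts from the right by $z\mapsto\gamma(z)(\mu)$ and whose left derivatives are all $O(\|h\|^n)$. This is a smooth Fr\'echet representation of moderate growth. The $K'$-finite eigenfunctions form an admissible module with an infinitesimal character, hence a module of finite length \cite{Wa}. So each $\tau_n$ is a Casselman--Wallach representation, and the increasing sequence $(\tau_n)_\HC$ stabilizes. By the Casselman--Wallach theorem, $\tau_n=\tau$ is independent of $n$ for large $n$.

Each $\eta\in\cE_\mu$ defines the symmetry breaking operator $\pi\otimes E^*\to\tau$ which sends $v$ to the function $h\mapsto\langle h\eta,v\rangle$. This embeds $\cE_\mu$ into $\Hom_{G'}(\pi,\tau\otimes E)$, which is finite-dimensional by (F).
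\end{proof}

\subsection{A wave equation}
We identify $\eta\in\pi^*$ with the tuple of functions $g\mapsto\langle\eta,\pi(g)v_i\rangle$. By the open mapping theorem, $\pi^*$ becomes the annihilator in $\cS'(G)^l$ of the kernel of \eqref{eq:CW}. Here $G$ acts by left translations, so $\cB$ acts by algebraic differential operators.

Define $\cS(G\times T)$ in the same way as $\cS(G)$, and call the elements of its dual \emph{tempered}. For tempered $\Phi$ and $\psi\in C_c^\infty(T)$ let $\Phi(\psi)\in\cS'(G)$ be the partial integral against $\psi$. Let $\cW$ be the space of all $\Phi\in\cS'(G\times T)^l\otimes E$ such that
\begin{equation}\label{eq:wave}
\Phi(\psi)\in(\pi^*\otimes E)^{K'}\quad\text{for all }\psi,\qquad z\Phi=\gamma(z)\Phi\quad\text{for all }z\in\cZ'.
\end{equation}
In the second equation $z$ acts on $\pi^*\otimes E$ and $\gamma(z)$ differentiates along $T$. The space $\cW$ is weakly closed. It is stable under $\cB$, under the $\partial_j$ and under translations by $T$.

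\subsection{Regularized Mellin transforms}
Fix one coordinate $x=x_j$, put $\partial=\partial_j$, and write $e^{t\partial}$ for the substitution $x\mapsto e^tx$. If $\Phi$ is tempered, then $e^{t\partial}\Phi$ grows at most exponentially in $t$. So there is $C>0$ such that the weak integrals
\[ R_+(s)\Phi=\int_0^\infty e^{-st}e^{t\partial}\Phi\,dt,\qquad R_-(s)\Phi=\int_{-\infty}^0e^{-st}e^{t\partial}\Phi\,dt \]
are tempered, holomorphic and bounded for $\pm\Re s>C$. Holomorphy and growth in $s$ always refer to the values on test functions. Integration by parts gives $(s-\partial)R_\pm(s)\Phi=\pm\Phi$. Hence for every polynomial $b$
\begin{equation}\label{eq:poly}
b(s)R_\pm(s)\Phi=R_\pm(s)\big(b(\partial)\Phi\big)\pm\frac{b(s)-b(\partial)}{s-\partial}\,\Phi.
\end{equation}
Let $\cD_0$ be the algebra of algebraic differential operators in the variables other than $x$. Every algebraic differential operator on $G\times T$ is a finite sum of terms $x^kD$ with $k\in\Z$ and $D\in\cD_0[\partial]$, and
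\begin{equation}\label{eq:shift}
R_\pm(s)(x^kD\Phi)=x^kD\,R_\pm(s-k)\Phi.
\end{equation}
Holonomic generalized functions are defined in Appendix~\ref{app:hol}.

\begin{lemma}\label{lem:mellin}
Let $\Phi$ be tempered and holonomic. Then $R_\pm(s)\Phi$ extend meromorphically to $\C$, and $\Phi_s=R_+(s)\Phi+R_-(s)\Phi$ has the following properties.
\begin{enumerate}
\item[\rm(i)] $\partial\Phi_s=s\Phi_s$.
\item[\rm(ii)] $\Phi_s$ is holonomic for all $s$ outside a countable set.
\item[\rm(iii)] If $\Phi_s=0$ for uncountably many $s$, then $b(\partial)\Phi=0$ for some polynomial $b\neq0$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $\Phi$ is scalar-valued. Lemma~\ref{lem:hol}(iv), applied to $x$ and to $x^{-1}$, gives polynomials $b_\pm\neq0$ and finitely many $D_k^\pm\in\cD_0[\partial]$ with $b_\pm(\partial)\Phi=\sum_{k\geq1}x^{\mp k}D_k^\pm\Phi$. By \eqref{eq:poly} and \eqref{eq:shift},
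\[ b_\pm(s)R_\pm(s)\Phi=\sum_{k\geq1}x^{\mp k}D^\pm_k\,R_\pm(s\pm k)\Phi\pm\frac{b_\pm(s)-b_\pm(\partial)}{s-\partial}\,\Phi. \]
By induction on $n$, the function $\prod_{i=0}^{n-1}b_\pm(s\pm i)\cdot R_\pm(s)\Phi$ extends holomorphically to $\pm\Re s>C-n$, with tempered values and polynomial growth in $s$. This gives the continuation, and (i) follows from $(s-\partial)R_\pm(s)\Phi=\pm\Phi$.

Ad (ii): Suppose that $s+\Z$ contains no pole of $R_\pm(\cdot)\Phi$. Let $\mathcal M$ be the holonomic module generated by $\Phi$. By \eqref{eq:shift}, $\Psi_s$ is defined for every $\Psi\in\mathcal M$. The map $\Psi\mapsto\Psi_s$ is $\cD_0$-linear, and it vanishes on $(\partial-s)\mathcal M$ by (i). So $\cD_0\Phi_s$ is a subquotient of $\mathcal M/(\partial-s)\mathcal M$, and it is holonomic by Lemma~\ref{lem:hol}(iii). By (i), the module generated by $\Phi_s$ in all variables is a quotient of the external product of $\cD_0\Phi_s$ with $\C[x^{\pm1}]x^s$. Hence it is holonomic.

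Ad (iii): By the identity theorem, $R_+(s)\Phi=-R_-(s)\Phi$ for all $s$. Take $n>2C$ and $b(s)=\prod_{i=0}^{n-1}b_+(s+i)$. Then $b(s)R_+(s)\Phi$ is entire and of polynomial growth, so it is a polynomial on each test function. By \eqref{eq:poly} the same holds for $R_+(s)(b(\partial)\Phi)$. This function tends to $0$ as $s\to+\infty$, so it vanishes. Applying $s-\partial$ gives $b(\partial)\Phi=0$.
\end{proof}

\begin{prop}\label{prop:torsion}
Every holonomic $\Phi\in\cW$ is annihilated by an element of $\Sigma$.
\end{prop}

\begin{proof}
Let $\cW_j$ be the set of holonomic $\Phi\in\cW$ with $\partial_i\Phi\in\C\Phi$ for $1\leq i\leq j$. It is stable under $\cB$ and under polynomials in the $\partial_i$. We prove the claim for $\Phi\in\cW_j$ by downward induction on $j$.

If $\Phi\in\cW_r$, then $\Phi=\eta\otimes e^\mu$ for some $\mu\in\tf_\C^*$, and $\eta\in\cE_\mu$ by \eqref{eq:wave}. The claim follows from Lemmas~\ref{lem:eigen} and~\ref{lem:wronskian}(ii).

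Assume the claim for $\cW_j$ and let $\Phi\in\cW_{j-1}$. Form $\Phi_s$ with respect to $x_j$. Since $\cW$ is weakly closed and translation invariant, $R_\pm(s)\Phi$ lies in $\cW$ in the range of convergence, and hence for all regular $s$. By Lemma~\ref{lem:mellin}, $\Phi_s\in\cW_j$ for all $s$ outside a countable set. Each such $\Phi_s$ is annihilated by an element of $\Sigma$. As $\Sigma$ is countable, a single $d\in\Sigma$ satisfies $(d\Phi)_s=d\Phi_s=0$ for uncountably many $s$. Lemma~\ref{lem:mellin}(iii) gives
\[ b(\partial_j)\,d\Phi=0\qquad\text{for some }b\neq0. \]
Choose such a pair $(b,d)$ with $\deg b$ minimal. If $b(s)=(s-s_0)b_1(s)$, then $b_1(\partial_j)d\Phi\in\cW_j$. This element is annihilated by some $d_1\in\Sigma$, so $b_1(\partial_j)d_1d\Phi=0$, contradicting minimality. Thus $b$ is constant and $d\Phi=0$.
\end{proof}

\subsection{Holonomic solutions of the wave equation}

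\begin{prop}\label{prop:wave}
For every $\eta\in(\widetilde V\otimes E)^{K'}$ there is a holonomic $\Phi\in\cW$ which is a real analytic function on $G\times\tf$ and satisfies $\Phi(\cdot,0)=\eta$.
\end{prop}

\begin{proof}
\emph{Step 1: Construction.} We use the notation of Appendix~\ref{app:sph}. Let $\psi\in C_c^\infty(\tf)$ be supported in the ball of radius $R$ around $0$, and put
\[ m_\psi(\nu)=\frac1{|W|}\sum_{w\in W}\int_\tf\psi(X)e^{\langle w\mu_\nu,X\rangle}\,dX,\qquad\nu\in(\af'_\C)^*. \]
This is a Paley--Wiener function of type $R$, invariant under the Weyl group of $\af'$. So $m_\psi=\widehat\phi_\psi$ for a unique $\phi_\psi\in C_c^\infty(K'\backslash G'/K')$, and $\phi_\psi$ is supported in the ball of radius $R$. By the inversion formula there are $C$ and $n$, independent of $\psi$ and $R$, with $\sup|\phi_\psi|\leq Ce^{CR}\|\psi\|_{C^n}$.

Let $\sigma$ be the representation of $G'$ on the Hilbert space $\cH^*\otimes E$. For a $K'$-fixed smooth vector $\zeta$ define a vector-valued generalized function $\Phi_\zeta$ on $\tf$ by $\Phi_\zeta(\psi)=\sigma(\phi_\psi)\zeta$. The volume of the ball of radius $R$ and the norm of $\sigma$ on it grow at most exponentially in $R$. After enlarging $C$ we therefore have
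\begin{equation}\label{eq:bound}
\|\Phi_\zeta(\psi)\|\leq Ce^{CR}\|\psi\|_{C^n}\|\zeta\|.
\end{equation}
The values of $\Phi_\zeta$ are $K'$-fixed, and $\Phi_\zeta$ is $W$-invariant. Applying the transpose of $\gamma(z)$ to $\psi$ multiplies $m_\psi(\nu)$ by $\gamma(z)(\mu_\nu)$, and so replaces $\phi_\psi$ by $z*\phi_\psi$. Hence
\begin{equation}\label{eq:intertwine}
\gamma(z)\Phi_\zeta=z\Phi_\zeta=\Phi_{z\zeta}\qquad(z\in\cZ').
\end{equation}

\emph{Step 2: Analyticity and initial value.} Let $\Omega\in\cZ'$ be the element of order two for which $\gamma(\Omega)$ is the Laplacian of $\tf$. Since $\eta$ is an analytic vector, $\|\Omega^k\eta\|\leq C_1^{k+1}(2k)!$ for some $C_1$ and all $k$. By \eqref{eq:bound}, the series
\[ \Psi(X,y)=\sum_{k\geq0}\frac{(-1)^ky^{2k}}{(2k)!}\,\Phi_{\Omega^k\eta}(X) \]
converges for $|y|<y_0$, with some $y_0>0$, and defines a generalized function on $\tf\times(-y_0,y_0)$. By \eqref{eq:intertwine} it is harmonic. So $\Phi_\eta=\Psi(\cdot,0)$ is a real analytic function with values in $\cH^*\otimes E$. The mean value property and \eqref{eq:bound} give $\|\Phi_\eta(X)\|=O(e^{C|X|})$.

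Let $(\psi_\epsilon)$ be an approximate identity on $\tf$. Then $m_{\psi_\epsilon}\to1$ pointwise and boundedly on $i(\af')^*$. For $\phi\in C_c^\infty(K'\backslash G'/K')$ the inversion formula shows that $\phi*\phi_{\psi_\epsilon}\to\phi$ uniformly, with supports in a fixed compact set. Thus $\sigma(\phi)\Phi_\eta(0)=\sigma(\phi)\eta$ for all such $\phi$. Both vectors are $K'$-fixed, so $\Phi_\eta(0)=\eta$.

Now put $\Phi(g,X)=\big(\langle\Phi_\eta(X),\pi(g)v_i\rangle\big)_i\in E^l$. This function is real analytic and of moderate growth. It lies in $\cW$ by \eqref{eq:intertwine}, and $\Phi(\cdot,0)=\eta$.

\emph{Step 3: Holonomicity.} For $p\in S(\tf_\C)$ let $p^W$ be its average over $W$. By $W$-invariance and \eqref{eq:intertwine},
\begin{equation}\label{eq:taylor}
(p\,\Phi_\eta)(0)=(p^W\Phi_\eta)(0)=\gamma^{-1}(p^W)\eta.
\end{equation}
We find a second function with this Taylor series. Let $U=G'_\C\cap\mathrm U(m)$ be the compact real form of $G'_\C$. Choose positive roots of $T_\C$ in $G'_\C$, with half sum $\rho$, and put
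\[ \Delta=e^\rho\prod_{\alpha>0}(1-e^{-\alpha}),\qquad\varpi(\mu)=\prod_{\alpha>0}\frac{\langle\mu,\alpha\rangle}{\langle\rho,\alpha\rangle}. \]
Consider the formal power series
\[ \Theta(X)=\frac1{|W|}\,\varpi\Big[\Delta(X)\sum_{k\geq0}\frac1{k!}\int_U(\Ad(u)X)^k\,du\Big], \]
where $\varpi$ acts as a differential operator in $X$. Its coefficients lie in $U(\g')^U=\cZ'$. On an irreducible algebraic representation of $G'_\C$ with infinitesimal character $\mu$, the sum over $k$ acts by the character at $\exp X$ divided by the dimension. By Weyl's character and dimension formulas, $\Theta(X)$ therefore acts by $|W|^{-1}\sum_we^{\langle w\mu,X\rangle}$. These $\mu$ are Zariski dense in $\tf_\C^*$, so
\begin{equation}\label{eq:theta}
(p\,\Theta)(0)=\gamma^{-1}(p^W)\qquad\text{for all }p\in S(\tf_\C).
\end{equation}

The function $f(h,g)=\big(\langle\sigma(h)\eta,\pi(g)v_i\rangle\big)_i$ extends holomorphically to a neighborhood of the identity in $G'_\C\times G_\C$. By \eqref{eq:taylor} and \eqref{eq:theta}, the two sides of
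\begin{equation}\label{eq:average}
\Phi(g,X)=\frac1{|W|}\,\varpi\Big[\Delta(X)\int_Uf\big(u\exp(X)u^{-1},g\big)\,du\Big]
\end{equation}
have the same Taylor series in $X$ for each $g\in G$ near $e$. Hence they agree near $(e,0)$.

The components of $f$ are sums of products of regular functions of $h$ with matrix coefficients of $V$ evaluated at $h^{-1}g$. By Lemmas~\ref{lem:coeff} and~\ref{lem:hol}(i),(ii), the function $(u,t,g)\mapsto f(utu^{-1},g)$ is holonomic on a neighborhood of $U\times\{e\}\times\{e\}$ in $G'_\C\times T_\C\times G_\C$. Let $\mathcal M$ be the module generated by its components. Integration over $U$ vanishes on $\g'\mathcal M$, where $\g'$ acts by left-invariant vector fields in $u$. So the integral in \eqref{eq:average} is holonomic by Lemma~\ref{lem:hol}(iii). By Lemma~\ref{lem:hol}(i), the germ of $\Phi$ at $(e,0)$ is holonomic. Since $\Phi$ is analytic and $G\times\tf$ is connected, $\Phi$ and its germ have the same annihilator.
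\end{proof}

\subsection{Proof of Theorems~\ref{thm:A} and~\ref{thm:B}}
By Sections~\ref{sec:geometry} and~\ref{sec:algebraic} it remains to prove (F)$\Rightarrow$(P). Let $p,q\in\cP$ be homogeneous with $c=\{p,q\}\neq0$, and let $\Sigma$ be the associated set.

We first show that every $\eta_0\in\widetilde V$ is annihilated by an element of $\Sigma$. Let $L$ be the finite-dimensional $K'$-module generated by $\eta_0$. By the Stone--Weierstrass theorem there is an algebraic representation $E$ of $G'_\C$ which contains $L^*$ as a $K'$-submodule. Let $\eta\in(L\otimes L^*)^{K'}\subseteq(\widetilde V\otimes E)^{K'}$ be the canonical tensor, and let $\Phi$ be as in Proposition~\ref{prop:wave}. By Proposition~\ref{prop:torsion}, $d\Phi=0$ for some $d\in\Sigma$. Evaluation at $X=0$ gives $d\eta=0$, so $dL=0$.

By Lemma~\ref{lem:symbol}, $c$ vanishes on $\cV(\widetilde V)$. Since $p$ and $q$ were arbitrary, $\cV(\widetilde V)$ satisfies (P). By Propositions~\ref{prop:geometry} and~\ref{prop:fg}, the $K'$-isotypic components of $\widetilde V$ are finitely generated over $\cZ'$.

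Now let $v\in V$, and let $\widetilde V_1$ be the sum of the finitely many isotypic components of $\widetilde V$ dual to the $K'$-types of $v$. Let $\eta_1,\ldots,\eta_n$ generate $\widetilde V_1$ over $\cZ'$. Choose $e_1,\ldots,e_n\in\Sigma$ successively such that $e_j\cdots e_1\eta_j=0$. Then $d=e_n\cdots e_1\in\Sigma$ annihilates all $\eta_j$, and hence $\widetilde V_1$, because it commutes with $\cZ'$. The transpose $d^\top$ commutes with $K'$, so $d^\top v$ is orthogonal to all of $\widetilde V$. Thus $d^\top v=0$. The principal symbols of $d^\top$ and $d$ agree up to sign. By Lemma~\ref{lem:symbol}, $c$ vanishes on $\cV(\pi)$.\qed

\section{Symmetry breaking for flag manifolds and the general linear group}\label{sec:flag}

We use the following facts about the wave front set $\operatorname{WF}(\pi)\subseteq\g$. It corresponds to $\cV(\pi)$ under the Kostant--Sekiguchi bijection~\cite{SV}. For irreducible $\pi$ it is the closure of a union of real orbits contained in one complex nilpotent orbit \cite{SV,Vo}. Finally, $\operatorname{WF}(\pi_{\xi,\lambda})=\Ad(G)\nf$, where $\nf$ is the Lie algebra of $N$ \cite{Ba,BV}. In particular $\cV(\pi_{\xi,\lambda})$ is independent of $\xi$ and $\lambda$.

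\subsection{Proof of Theorem~\ref{thm:C}}
Since $P$ meets every component of $G$, we may assume that $G$ and $G'$ are connected. By Theorem~\ref{thm:A} it suffices to prove each implication for one choice of $(\xi,\lambda)$.

\emph{Case 1: $P'$ has no open orbit.} Then $P'_\C$ has no dense orbit on $G_\C/P_\C$, because $G/P$ is Zariski dense. By Rosenlicht's theorem there is a non-constant $P'$-invariant rational function $f$, which we may take real on $G/P$. The bounded functions $e^{itf}$, $t\in\R$, are linearly independent. Let $\pi$ be the representation on smooth densities on $G/P$. The formula
\[ A_t\omega(h)=\int_{G/P}e^{itf}\,\pi(h^{-1})\omega \]
defines linearly independent symmetry breaking operators $\pi\to C^\infty(G'/P')$. So (F) fails.

\emph{Case 2: $P'$ has an open orbit.} We use finite-dimensional representations, in the spirit of \cite{Ko14}. Embed $G/P$ into the projective space of $\bigwedge^{\dim\nf}\g$ as the orbit of the line $\bigwedge^{\dim\nf}\nf$, and fix a $K$-invariant Euclidean norm. For $s\in\C$ let $\pi_s$ be the representation on smooth even functions on the cone over $G/P$ which are homogeneous of degree $2s$. It is of the form $\pi_{\mathbf1,\lambda}$. Division by $|y|^{2s}$ identifies all $(\pi_s)_\HC$ with one space $V$ of functions on $G/P$, and $\pi_s(u)v$ is polynomial in $s$ for $u\in U(\g)$ and $v\in V$.

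For $k\in\Z_{\geq0}$ the homogeneous polynomials of degree $2k$ define a completely reducible finite-dimensional subrepresentation $E_k\subseteq\pi_k$. As subspaces of $V$, the $E_k$ increase and contain the constant function $\mathbf1$. Their union is $V$ by the Stone--Weierstrass theorem.

If a subgroup of $G$ has an open orbit on $G/P$, then its eigenspaces in $E_k$ have dimension at most one. Indeed, an eigenvector which vanishes at one point of the open orbit vanishes on the orbit, and hence everywhere by analyticity. We apply this twice.

First, the unipotent radical opposite to $N$ has an open orbit, so $E_k$ is irreducible. Given a $K$-type, choose $k$ such that $E_k$ contains its isotypic component. There are $u_i\in U(\g)$ such that the $\pi_k(u_i)\mathbf1$ form a basis of this component. The projections of the $\pi_s(u_i)\mathbf1$ then form a basis for all but finitely many $s$. So $\mathbf1$ is a cyclic vector of $(\pi_s)_\HC$ for all $s$ outside a countable set.

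Second, an irreducible finite-dimensional representation of $G'$ with a non-zero $K'$-fixed vector contains a $P'$-stable line, by the Cartan--Helgason theorem \cite[Chapter~V]{He}. It therefore occurs in $E_k$ at most once, and $\cB$ acts on it by scalars. Hence $\pi_k([a,b])\mathbf1=0$ for all $a,b\in\cB$ and all $k$. By polynomiality, $\pi_s([a,b])\mathbf1=0$ for all $s$.

Choose $s$ such that $\mathbf1$ is cyclic. If $a,b$ have principal symbols $p,q$ and $\{p,q\}\neq0$, then $\{p,q\}$ is the principal symbol of $[a,b]$. By Lemma~\ref{lem:symbol}, $\cV(\pi_s)$ satisfies (P). So $\pi_s$ satisfies (F).\qed

\subsection{Proof of Theorem~\ref{thm:D}}
Nilpotent orbits of $\GL(n,\mathbb F)$ are classified by their Jordan types, and distinct ones lie in distinct complex orbits. Thus $\operatorname{WF}(\pi)$ is the closure of one orbit. This closure is $\Ad(G)\nf$ for the parabolic subgroup $P_\pi$ whose block sizes form the transposed partition. Hence $\cV(\pi)=\cV(\Ind_{P_\pi}^G\mathbf1)$, and the claim follows from Theorems~\ref{thm:A} and~\ref{thm:C}.\qed

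\appendix

\section{Holonomic functions}\label{app:hol}

For a connected complex reductive group $Y$ let $\cD(Y)$ be its algebra of algebraic differential operators. It acts on holomorphic functions on open subsets of $Y$ and on generalized functions on real forms of $Y$. Such a function is called \emph{holonomic} if each of its components generates a holonomic $\cD(Y)$-module.

Holonomic modules are stable under subquotients, extensions, tensor products, and direct and inverse images \cite[Chapter~3]{HTT}. This gives (i)--(iii) below. Statement (iv) is the existence of $b$-functions \cite{Be,Ka}, applied to the direct image of the module on $Y_0\times\C$.

\begin{lemma}\label{lem:hol}
\begin{enumerate}
\item[\rm(i)] Holonomic functions form a $\cD(Y)$-module. For $Y=Y_0\times T_\C$ it is stable under multiplication by $e^\mu$, $\mu\in\tf_\C^*$.
\item[\rm(ii)] The pull-back of a holonomic holomorphic function by a morphism of varieties is holonomic.
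\item[\rm(iii)] Let $\mathcal M$ be a holonomic $\cD(Y_0\times Y_1)$-module, and let the Lie algebra $\mathfrak y_1$ of $Y_1$ act by left-invariant vector fields. Then $\mathcal M/\mathfrak y_1\mathcal M$ is holonomic over $\cD(Y_0)$. If $Y_1=\C^\times$, so is $\mathcal M/(x\partial_x-s)\mathcal M$ for every $s\in\C$.
\item[\rm(iv)] If $\Phi$ is an element of a holonomic $\cD(Y_0\times\C^\times)$-module, there is a polynomial $b\neq0$ with $b(x\partial_x)\Phi\in\sum_{k\geq1}x^k\,\cD(Y_0)[x\partial_x]\,\Phi$.
\end{enumerate}
\end{lemma}

The next fact is well known (cf.\ \cite{Gi}).

\begin{lemma}\label{lem:coeff}
For $v\in V$ and $\eta\in\widetilde V$ the function $g\mapsto\langle\eta,\pi(g)v\rangle$ is holonomic.
\end{lemma}

\begin{proof}
The function is $\kf$-finite on both sides and finite under the center of $U(\g)$. So its characteristic variety lies in the set of $(g,x)\in G_\C\times\g_\C$ with $x$ nilpotent and $x,\Ad(g)x\in\s_\C$. For each of the finitely many nilpotent orbits $O$, the part with $x\in O$ maps to $(O\cap\s_\C)^2$ with fibers of dimension $\dim G_\C-\dim O$. By \cite{KR}, $\dim(O\cap\s_\C)\leq\frac12\dim O$. Thus the set has dimension at most $\dim G_\C$.
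\end{proof}

\section{The spherical transform}\label{app:sph}

For $\nu\in(\af'_\C)^*$ the spherical principal series of $G'$ with parameter $\nu$ has infinitesimal character $\mu_\nu=\nu+\rho_{\mathfrak m'}\in\tf_\C^*$. The orbit $W\mu_\nu$ depends only on the orbit of $\nu$ under the Weyl group of $\af'$. A function $\phi\in C_c^\infty(K'\backslash G'/K')$ acts on the spherical vector by a scalar $\widehat\phi(\nu)$. The transform takes convolution to multiplication, and $\widehat{z*\phi}(\nu)=\gamma(z)(\mu_\nu)\widehat\phi(\nu)$ for $z\in\cZ'$. We use two classical results \cite{GV}, \cite[Chapter~IV]{He}.

\emph{Paley--Wiener theorem.} The map $\phi\mapsto\widehat\phi$ is a bijection from the functions supported in the ball $K'\exp\{X\in\af':|X|\leq R\}K'$ onto the Weyl group invariant entire functions which are $O\big((1+|\nu|)^{-n}e^{R|\Re\nu|}\big)$ for every $n$.

\emph{Inversion formula.} For suitably normalized measures,
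\[ \phi(h)=\int_{i(\af')^*}\widehat\phi(\nu)\,\varphi_\nu(h^{-1})\,|\mathbf c(\nu)|^{-2}\,d\nu. \]
For imaginary $\nu$ the spherical function $\varphi_\nu$ is bounded by $1$, and $|\mathbf c(\nu)|^{-2}$ has polynomial growth.

\end{document}
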